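\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Up}{\mathsf U}
\newcommand{\Dn}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp phase transitions for planar bootstrap percolation\\ and percolation games}
\author{Claude}
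\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the phase transition is sharp for every bootstrap percolation model with nearest-neighbour rules on the square or triangular lattice: above the critical density, the infection time of the origin has an exponential tail. No symmetry or orientation is assumed. This settles a conjecture of Hartarsky for these models, among them directed triangular bootstrap percolation, and shows that the associated kinetically constrained models have a spectral gap at every density above their ergodicity threshold. The result comes from a theorem on monotone automata with random rules on periodic planar graphs. We apply the same theorem to the percolation game of Sep\'ulveda and Ziliotto. For all values of the parameter but possibly one, its value is $0$ if and only if the configuration contains an explicit structure, which we call a trap.
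\end{abstract}

\section{Introduction}

Bootstrap percolation was proposed by Chalupa, Leath and Reich \cite{CLR} as a model of disordered magnets, and it has since become a standard tool in the study of glassy dynamics. In the general form due to Bollob\'as, Smith and Uzzell \cite{BSU}, one fixes a finite family $\mathcal U$ of finite subsets of $\Z^2\setminus\{0\}$, called rules. Each site starts infected with probability $p$, independently, and a site $z$ becomes infected once $z+U$ is entirely infected for some rule $U$. Oriented site percolation is the case of the single rule $\{(1,0),(0,1)\}$. The process can be read as a game: one player names a rule $U$, and the other moves a token from $z$ to a site of $z+U$. A site is never infected exactly when the second player, starting there, can avoid the initial infections forever.

Each family has a critical density $p_*$ above which the whole lattice is eventually infected, and the families with $p_*>0$ were identified in \cite{BSU,BBPS}. The transition is called \emph{sharp} if the infection time of the origin has an exponential tail for every $p>p_*$. The question of sharpness goes back to Schonmann \cite{Sch}, and Hartarsky \cite{H21} conjectured a positive answer for all families. When $0<p_*<1$, it is known if all the rules lie in a common open half-plane \cite{H22}, that is, if the token always advances in a fixed direction. It is also known for a few models whose threshold reduces to that of oriented percolation \cite{H21}.

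We remove the orientation assumption for planar models. Our starting point is a question of Sep\'ulveda and Ziliotto \cite{SZ} about a percolation game, which turns out to be a sharpness problem of this kind.

\subsection{Results}

We work on a periodic planar graph. Each vertex becomes infected according to a monotone rule, which looks at the neighbouring vertices and at finitely many independent Bernoulli variables of parameter $p$. We assume that there is one direction in which the infecting player is able to push the token. He remains free to send it in the other directions too. Our main result, Theorem \ref{t.main}, states that every such automaton has a sharp phase transition.

For bootstrap percolation, the assumption on the direction fails only in trivial cases. Corollary \ref{c.bootstrap} therefore gives sharpness for \emph{every} family of nearest-neighbour rules on the square or triangular lattice. One example is directed triangular bootstrap percolation,
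\[
\mathcal U=\big\{\{(1,0),(0,1)\},\ \{(1,0),(-1,-1)\},\ \{(0,1),(-1,-1)\}\big\},
\]
the motivating model of \cite{BBPS}, for which sharpness was open to our knowledge. Corollary \ref{c.kcm} deduces that, for the corresponding kinetically constrained models, the threshold for ergodicity and the threshold for a positive spectral gap coincide.

The game of \cite{SZ} is played on the square lattice turned by $\pi/4$, whose edges are open with probability $p$. At each stage Player 1 decides whether the token goes up or down, Player 2 then decides whether it goes left or right, and Player 1 pays $1$ if the edge crossed is open. Sep\'ulveda and Ziliotto proved that the long-run value $v_p$ equals $1$ exactly when $p$ is at least the critical parameter $p_c$ of oriented percolation. They also showed that a horizontal chain of closed squares forces $v_p=0$, and they asked for a structure whose existence is equivalent to $v_p=0$.

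Call a nonempty set of vertices a \emph{trap} if each of its vertices has both upper edges, or both lower edges, closed and leading into the set. Theorem \ref{t.game} shows that, away from one critical parameter, $v_p=0$ if and only if there is a trap. The difficulty is that Player 1 might obtain a zero average cost without any trap, by moving between larger and larger finite structures. This is how Player 2 obtains the value $1$ at $p_c$ in \cite{SZ}. Sharpness prevents it from happening on an interval of parameters.

Two cases are outside our results. We do not treat general rules whose edges cross each other, so Hartarsky's conjecture remains open in full generality. We also say nothing about the critical parameter itself.

On the side of game theory, percolation games were introduced in \cite{GZ}. The results of \cite{GZ,ALMSZ} rely on an orientation, and those of \cite{GV} concern a single player. The maximal set from which a player can avoid all costs is the healthy set of a monotone automaton. Theorem \ref{t.main} describes it in any planar game in which the opponent is able to force a drift.

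On the side of probability, the classical proofs of sharpness \cite{Men,AB} use that a connection is witnessed by a single path. Here it is witnessed by a strategy, which branches. The decision tree method of \cite{DRT}, used in \cite{H21,H22}, needs to explore the healthy set while revealing few variables. Without an orientation, one cannot tell whether a site is healthy before looking on all sides of it, and the method then gives sharpness only for a modified order parameter \cite{H21}. We go back instead to nested circuits and threshold inequalities, in the spirit of \cite{Kes,BR}. As the models have no symmetry, we cannot use Russo--Seymour--Welsh estimates.

\subsection{Overview of the proofs}

Suppose that, on an interval of parameters, every site is eventually infected but not exponentially fast. We truncate the dynamics at range $N$. A path that moves from left to right through sites left healthy by the truncated dynamics is called a \emph{wall}.

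The first step shows that walls cross straight lines. For any slope, with a probability at least $k^{-\eps}$, a wall crosses a given line of that slope with a margin $k$, for some large $k$. Otherwise a renormalization argument, modelled on that of Gou\'er\'e \cite{Gou} for Boolean percolation, yields exponential decay. For a suitable slope, this happens both upwards and downwards. The margin makes these events almost invariant under vertical translations. We compare the influences of translated events, as in \cite{DKT}, and find that a small decrease of $p$ raises their probabilities to $1/2$. Four such walls enclose the origin. By planarity, the infected cluster of the origin then has diameter at most $N/2$.

A cluster that small is already present at range $N/2$, so we would like to descend through the scales. This requires summable error probabilities, and the second step provides them. Talagrand's inequality is not enough, because the variables near the origin may have large influences. We use a variant in which the logarithmic gain depends only on the probability that a variable turns a cluster of intermediate size into a large one. Such a variable is pivotal for all the vertices of that cluster, so this probability is polynomially small by translation invariance. Descending through the scales, we find that the infected cluster of the origin stays bounded with positive probability, a contradiction.

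Section \ref{s.prelim} contains the threshold inequality. Section \ref{s.model} defines the automata and states the main theorem. The two steps are carried out in Sections \ref{s.walls} and \ref{s.sharp}. Sections \ref{s.bootstrap} and \ref{s.game} give the applications to bootstrap percolation and to the game, and Section \ref{s.persp} lists some questions.

\section{Preliminaries on sharp thresholds}\label{s.prelim}

In this section $\omega=(\omega_i)$ is a finite family of independent Bernoulli variables of parameter $p$, called \emph{bits}. We fix $0<p_1<p_2<1$ and take $p\in[p_1,p_2]$. Write $\omega^{i\to b}$ for the configuration in which bit $i$ is set to $b$, and
\[
\nabla_i f=f(\omega^{i\to1})-f(\omega^{i\to0}),\qquad \Inf_i(A)=\E_p|\nabla_i\1_A|.
\]
We use Harris' inequality and Russo's formula $\frac{d}{dp}\E_pf=\sum_i\E_p\nabla_if$; see \cite{Gri}. Let $T_t$ be the semigroup that resamples each bit at rate one. It is hypercontractive, by the logarithmic Sobolev inequality on two points and tensorization.

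\begin{theorem}[see \cite{DS}]\label{t.hyper}
There is $a>0$, depending only on $p_1$ and $p_2$, such that $\|T_tg\|_2\le\|g\|_{1+e^{-at}}$ for every function $g$ and every $t\ge0$.
\end{theorem}

The next lemma is a variant of Talagrand's inequality \cite{Tal}. Its proof follows the semigroup argument of \cite{CL}.

\begin{lemma}\label{l.tal}
There is $c_0>0$, depending only on $p_1$ and $p_2$, with the following property. Let $f$ be an increasing $\{0,1\}$-valued function and $g$ a real function. Let $g_i$ be $\{0,1\}$-valued functions such that, for some $\rho\in(0,1)$ and all $i$,
\[
\nabla_ig\le g_i\le\nabla_if\qquad\text{and}\qquad\E_pg_i\le\rho .
\]
Then $\frac{d}{dp}\E_pf\ge c_0\log(1/\rho)\Cov_p(f,g)$.
\end{lemma}

\begin{proof}
Expanding $f$ and $g$ in the orthonormal product basis, which diagonalizes $T_t$, gives
\[
\Cov_p(f,g)=p(1-p)\sum_i\int_0^\infty e^{-t}\,\E_p[\nabla_if\cdot T_t\nabla_ig]\,dt .
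\]
Put $\beta(t)=(1+e^{-at})^{-1}-\frac12$. Since $\nabla_if$ takes values in $\{0,1\}$, the Cauchy--Schwarz inequality and Theorem \ref{t.hyper} give
\[
\E_p[\nabla_if\cdot T_t\nabla_ig]\le\E_p[\nabla_if\cdot T_tg_i]
\le(\E_p\nabla_if)^{1/2}(\E_pg_i)^{1/2+\beta(t)}\le\rho^{\beta(t)}\,\E_p\nabla_if .
\]
The function $\beta$ is increasing and concave, so $\beta(t)\ge\beta(1)\min(t,1)$. Hence $\int_0^\infty e^{-t}\rho^{\beta(t)}dt\le2/(\beta(1)\log(1/\rho))$. Russo's formula concludes.
\end{proof}

Taking $g=f$ and $g_i=\nabla_if$ recovers the usual statement: if $A$ is increasing or decreasing and all its influences are at most $\rho$, then
\begin{equation}\label{e.tal}
\Big|\frac{d}{dp}\P_p(A)\Big|\ge c_0\log(1/\rho)\,\P_p(A)(1-\P_p(A)).
\end{equation}

\section{The model}\label{s.model}

Let $\G=(V,E)$ be a connected graph drawn in $\R^2$ with straight edges that meet only at common endpoints. We assume that it is invariant under the translations of $\Z^2$, with finitely many orbits of vertices and of edges. Each point of $\Z^2$ carries the same finite number of bits. Under $\P_p$, the bits are independent and equal to $1$ with probability $p$.

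\begin{definition}\label{d.aut}
A \emph{planar automaton} is a collection of functions $\phi_z(\omega,A)\in\{0,1\}$, for $z\in V$ and $A\subseteq V$, such that:
\begin{enumerate}
\item[(i)] $\phi_z$ is nondecreasing in $\omega$ and in $A$, and the collection commutes with the translations of $\Z^2$;
\item[(ii)] $\phi_z$ depends on finitely many bits, and it depends on $A$ only through the neighbours of $z$;
\item[(iii)] there is a linear form $\ell$ such that $\phi_z(\omega,A)=1$, for all $z$ and $\omega$, whenever $A$ contains every neighbour $y$ of $z$ with $\ell(y)>\ell(z)$.
\end{enumerate}
\end{definition}

The infected set evolves by $A_0=\emptyset$ and $A_{t+1}=A_t\cup\{z:\phi_z(\omega,A_t)=1\}$. The \emph{infection time} of $z$ is $\tau_z=\inf\{t:z\in A_t\}$, and the critical parameter is
\[
p_*=\inf\{p\in[0,1]:\ \P_p(\tau_z<\infty)=1\text{ for all }z\in V\},
\]
with $\inf\emptyset=1$.

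\begin{theorem}\label{t.main}
For every planar automaton and every $p>p_*$, there are $c,C>0$ such that
\[
\P_p(\tau_z>t)\le Ce^{-ct}\qquad\text{for all }z\in V\text{ and }t\ge0.
\]
\end{theorem}

We begin with some normalizations. There are finitely many edge directions, so (iii) survives a small perturbation of $\ell$. We may therefore take $\ell$ nonzero and rational and, after a change of coordinates in $GL_2(\Z)$, equal to the abscissa. We translate the drawing so that the origin $o$ is a vertex. Distances and diameters refer to the supremum norm. Fix an integer $R\ge1$ such that edges have length at most $R$, non-vertical edges have slope in $[-R,R]$ and horizontal extent at least $1/R$, and $\phi_z$ depends only on the bits within distance $R$ of $z$.

Following \cite{AL}, we truncate the dynamics by means of sets that infect themselves. A set $Y\subseteq V$ is \emph{internally infected} if the dynamics in which only vertices of $Y$ may become infected eventually infects all of $Y$. For real $N\ge1$, let
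\[
I_N=\text{the union of all connected internally infected sets of diameter at most }N .
\]
Let $X_N(z)$ be the diameter of the connected component of $z$ in $I_N$, with $X_N(z)=0$ if $z\notin I_N$. We write $X_N=X_N(o)$. The set $I_N$ is increasing in $\omega$ and in $N$. The event $\{z\in I_N\}$ depends only on the bits within distance $N+R$ of $z$, and so $\{X_N(z)>L\}$ depends on finitely many bits.

\begin{lemma}\label{l.basic}
The following hold for every $\omega$.
\begin{enumerate}
\item[(a)] If $\tau_z<\infty$, then $z\in I_N$ for all large $N$.
\item[(b)] There is a constant $t_N$, not depending on $\omega$, such that $\tau_z\le t_N$ for all $z\in I_N$.
\item[(c)] If $X_N\le L$ and $1\le L\le N$, then $X_L=X_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (i), a union of internally infected sets is internally infected. By (ii), so is each connected component of an internally infected set.

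For (a), let $d$ be the graph distance and $Y=\{y:\tau_y+d(y,z)\le\tau_z\}$. If $y\in Y$, then every neighbour of $y$ infected before $y$ is in $Y$. Thus the finite set $Y$ is internally infected, and so is the component of $z$ in $Y$.

For (b), the dynamics restricted to a finite set infects at least one new vertex at each step until it stops. We may take for $t_N$ the maximal cardinality of a set of vertices of diameter at most $N$.

For (c), the component of $o$ in $I_N$ is either empty, or connected, internally infected and of diameter at most $L$. It is therefore contained in $I_L$. Since $I_L\subseteq I_N$, it is also the component of $o$ in $I_L$.
\end{proof}

We prove Theorem \ref{t.main} by contradiction. By monotonicity it is enough to treat $p<1$. Throughout Sections \ref{s.walls} and \ref{s.sharp}, we assume that
\begin{equation}\label{e.H}\tag{H}
p_*<p_1<p_2<1,\text{ and the conclusion of Theorem \ref{t.main} fails at }p=p_2 .
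\end{equation}
We put $q=(p_1+p_2)/2$. Since $p_1>p_*$, Lemma \ref{l.basic}(a) gives $\P_{p_1}(z\notin I_N)\to0$ as $N\to\infty$, for each $z$. If $X_N\le L$, then some vertex within distance $L+R$ of $o$ lies outside $I_N$. Consequently,
\begin{equation}\label{e.big}
\lim_{N\to\infty}\P_{p_1}(X_N\le L)=0\qquad\text{for every fixed }L .
\end{equation}

\section{Walls surround the origin}\label{s.walls}

The goal of this section is the following estimate.

\begin{proposition}\label{p.enclose}
Under \eqref{e.H}, we have $\P_q(X_N\le N/2)\ge1/16$ for all large $N$.
\end{proposition}

Let $N$ be large and $n=\lfloor N/(12R)\rfloor$. A \emph{wall} is a path in $V\setminus I_N$ along which the abscissa is strictly increasing. Its drawing is the graph of an $R$-Lipschitz function $\gamma$. We say that the wall \emph{spans} an interval if $\gamma$ is defined on it. For integers $a$ and $b$, define
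\begin{align*}
\Up(a,b)&=\{\text{some wall spanning }[-n,2n]\text{ has }\gamma(0)\le a\text{ and }\gamma(n)\ge b\},\\
\Dn(a,b)&=\{\text{some wall spanning }[-n,2n]\text{ has }\gamma(0)\ge a\text{ and }\gamma(n)\le b\}.
\end{align*}
These events are decreasing and depend on finitely many bits. Their probabilities depend on $a$ and $b$ only through $b-a$. The event $\Up(0,b)$ is empty for $b>Rn$, and $\Dn(0,b)$ is empty for $b<-Rn$.

We first show that every line is crossed, in one direction or the other, with a large margin.

\begin{lemma}\label{l.cross}
Assume \eqref{e.H}, and let $\eps>0$ and $k_0\ge1$. For all large $N$ and every $s\in\Z$, there is an integer $k\ge k_0$ such that
\[
\P_{p_2}(\Up(0,s+k))\ge k^{-\eps}\qquad\text{or}\qquad\P_{p_2}(\Dn(0,s-k))\ge k^{-\eps}.
\]
\end{lemma}

\begin{proof}
We write $\P=\P_{p_2}$. Suppose that both probabilities are less than $k^{-\eps}$ for all $k\ge k_0$. We show that, if $N$ exceeds a constant independent of $s$, then the infection times have exponential tails.

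For a wall $\gamma$ and $t\in\Z$, let $y_t=\gamma(tn)-ts$ be its height above the line of slope $s/n$. For integers $m,h\ge1$, let $E(m,h)$ be the event that some wall spanning $[-n,(m+1)n]$ has $y_t\in[0,h]$ for all $0\le t\le m$. Translation by the lattice vector $(tn,ts+a)$ shifts the indices by $t$ and the heights by $a$. The event $E(m,h)$ depends only on bits whose abscissa is within $n+N+2R$ of $[0,mn]$. Since $N\le24Rn$ and $n\ge R$, translates whose ranges of indices are at mutual distance at least $M=55R$ are independent.

\paragraph{Step 1: a recursion.}
Fix a multiple $\lambda$ of $4$ with $(\lambda/3)^\eps>9$. For $j\ge1$, set
\[
m_j=3^jM,\qquad h_j=\lambda^j,\qquad k_j=\lfloor h_j/(8m_j)\rfloor,\qquad e_j=\P(E(m_j,h_j)).
\]
Take $j$ so large that $k_j\ge k_0$, and consider a wall realizing $E(m_j,h_{j+1})$. There are two cases.

In the first case, $|y_{t+1}-y_t|\le h_j/(4m_j)$ for all $0\le t<m_j$. Let $a$ be the multiple of $h_j/4$ such that $y_0\in[a+h_j/4,a+h_j/2)$. Then $y_t\in[a,a+h_j]$ for all $0\le t\le m_j$, so a translate of $E(m_j,h_j)$ occurs. There are at most $5\lambda$ possible values of $a$.

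In the second case, $|y_{t+1}-y_t|>2k_j$ for some $t$. Then there is a multiple $a\in[0,h_{j+1}]$ of $k_j$ such that either $y_t\le a$ and $y_{t+1}\ge a+k_j$, or $y_t\ge a$ and $y_{t+1}\le a-k_j$. Thus a translate of $\Up(0,s+k_j)$ or of $\Dn(0,s-k_j)$ occurs. There are $m_j$ values of $t$ and at most $17\lambda m_j$ values of $a$.

A wall realizing $E(m_{j+1},h_{j+1})$ realizes a translate of $E(m_j,h_{j+1})$ in the first third of its range, and another one in the last third. These translates are independent. Therefore
\begin{equation}\label{e.rec}
e_{j+1}\le(5\lambda e_j+\eta_j)^2,\qquad\text{where }\eta_j=34\lambda m_j^2k_j^{-\eps}.
\end{equation}
The numbers $\eta_j$ do not depend on $N$ or $s$, and they tend to $0$ by the choice of $\lambda$.

Let $\kappa=(6\lambda)^{-2}$, and fix $j_0$ such that $k_j\ge k_0$ and $\eta_j\le\kappa$ for all $j\ge j_0$. The event $E(m_{j_0},h_{j_0})$ requires a vertex outside $I_N$ within distance $R$ of the fixed segment $\{0\}\times[0,h_{j_0}]$. Hence $e_{j_0}\le\kappa$ for large $N$, uniformly in $s$. By \eqref{e.rec}, $e_j\le\kappa$ for all $j\ge j_0$. The number $e=\limsup_je_j$ then satisfies $e\le25\lambda^2e^2\le\frac{25}{36}e$, so $e_j\to0$.

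\paragraph{Step 2: exponential decay.}
Fix such an $N$, and then $j$ with $e_j<1/5$ and $4m_j(Rn+|s|)\le h_j$. Every wall satisfies $|y_{t+1}-y_t|\le Rn+|s|$, so at this scale only the first case can occur.

Let $z$ be a vertex. By periodicity we may assume that its abscissa lies in $[-n-1,-n]$. Suppose that a wall starting at $z$ spans $[-n,2rm_jn]$. For each $0\le i<r$, it realizes a translate of $E(m_j,h_j)$ on the indices $[2im_j,(2i+1)m_j]$, at a height $a_i\in\frac{h_j}4\Z$ chosen as in the first case. There are boundedly many values of $a_0$, and at most $5$ values of $a_{i+1}$ given $a_i$. For fixed $(a_i)$, the $r$ translates are independent. So such a wall exists with probability at most $C(5e_j)^r$.

Finally, suppose that $\tau_z>t_N+t$. By Definition \ref{d.aut}(iii), $z$ has a neighbour of larger abscissa whose infection time exceeds $t_N+t-1$. Repeating this and using Lemma \ref{l.basic}(b), we obtain a wall that starts at $z$ and has $t$ edges. Its horizontal extent is at least $t/R$. Thus $\tau_z$ has an exponential tail, against \eqref{e.H}.
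\end{proof}

Next we exchange the margin for a gain in probability.

\begin{lemma}\label{l.margin}
There are $\eps>0$ and $k_1\ge2$, depending only on $p_1$ and $p_2$, such that for all $N$, all $s\in\Z$ and all integers $k\ge k_1$,
\begin{align*}
\P_{p_2}(\Up(0,s+k))\ge k^{-2\eps}\quad&\Longrightarrow\quad\P_q(\Up(0,s))\ge1/2,\\
\P_{p_2}(\Dn(0,s-k))\ge k^{-2\eps}\quad&\Longrightarrow\quad\P_q(\Dn(0,s))\ge1/2.
\end{align*}
\end{lemma}

\begin{proof}
The second implication is the first one for the automaton reflected in the horizontal axis. To prove the first, let $B_j=\Up(0,s+j)$ and $\alpha_j(p)=\P_p(B_j)$ for $0\le j\le k$. This quantity is nonincreasing in $j$ and in $p$. If the implication fails, then
\begin{equation}\label{e.range}
k^{-2\eps}\le\alpha_j(p)\le1/2\qquad\text{for all }0\le j\le k\text{ and }p\in[q,p_2].
\end{equation}

Fix $p\in[q,p_2]$ and put $w=\lfloor k^{1/4}\rfloor$. For $w\le j\le k-w$, let $d_j=\alpha_{j-w}-\alpha_{j+w}$. These nonnegative numbers sum to at most $2w$. Hence, for large $k$, at least $k/2$ of them are at most $8k^{-3/4}$. Consider such an index $j$.

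For $0\le v\le w$, the translate of $B_j$ by $(0,v)$ is $\Up(v,s+j+v)$. Both $B_j$ and this translate contain $\Up(0,s+j+w)$ and are contained in $\Up(w,s+j)$. Their symmetric difference therefore has probability at most $d_j$. For any two events,
\[
|\Inf_i(B)-\Inf_i(B')|\le\frac{\P_p(B\triangle B')}{\min(p,1-p)} .
\]
Let $\rho$ be the largest influence of a bit on $B_j$. It follows that $w$ distinct vertical translates of this bit each have influence at least $\rho-Ck^{-3/4}$ on $B_j$, where $C$ depends only on $p_1$ and $p_2$.

If $\rho>k^{-1/8}$, Russo's formula gives $-\alpha_j'\ge w(k^{-1/8}-Ck^{-3/4})\ge\log k$ for large $k$. If $\rho\le k^{-1/8}$, then \eqref{e.tal} and \eqref{e.range} give $-\alpha_j'\ge\frac{c_0}{16}\alpha_j\log k$. With $c_1=\min(1,c_0/16)$, we conclude that
\[
-\frac{d}{dp}\sum_{j=0}^k\log\alpha_j(p)\ge\frac{c_1}2\,k\log k\qquad\text{for all }p\in[q,p_2].
\]
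By \eqref{e.range}, the integral of the left side over $[q,p_2]$ is at most $4\eps k\log k$. This is a contradiction if $\eps<c_1(p_2-q)/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.enclose}]
Take $\eps$ and $k_1$ from Lemma \ref{l.margin}, and apply Lemma \ref{l.cross} with $k_0=k_1+1$. Call $s\in\Z$ \emph{low} if $\P_{p_2}(\Up(0,s+k))\ge k^{-\eps}$ for some $k\ge k_0$. No $s\ge Rn$ is low. Every $s\le-Rn$ is low, because the other alternative of Lemma \ref{l.cross} is impossible there. Let $s$ be the smallest integer that is not low.

Lemmas \ref{l.cross} and \ref{l.margin} give $\P_q(\Dn(0,s))\ge1/2$. Since $s-1$ is low, there is $k\ge k_0$ with $\P_{p_2}(\Up(0,s+k-1))\ge k^{-\eps}\ge(k-1)^{-2\eps}$. Hence $\P_q(\Up(0,s))\ge1/2$ as well.

By Harris' inequality, these two events and their translates by $(-n,-s)$ all occur with probability at least $1/16$. In that case there are four walls spanning $[-n,n]$ such that
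\[
\begin{array}{llll}
\gamma_1(0)\le0,&\gamma_1(n)\ge s,\qquad\qquad&\gamma_2(0)\ge0,&\gamma_2(n)\le s,\\[2pt]
\gamma_3(0)\le0,&\gamma_3(-n)\ge-s,&\gamma_4(0)\ge0,&\gamma_4(-n)\le-s .
\end{array}
\]
Set $\gamma^-=\max(\gamma_1,\gamma_3)$ and $\gamma^+=\min(\gamma_2,\gamma_4)$. Then $\gamma^-(0)\le0\le\gamma^+(0)$, while $\gamma^-\ge\gamma^+$ at $n$ and at $-n$. The set
\[
W=\{(x,y):|x|\le n,\ \gamma^-(x)<y<\gamma^+(x)\}
\]
is therefore open, and its boundary lies on the four walls. The Lipschitz bound gives $\gamma^+(0)-\gamma^-(0)\le2Rn$, so $W\subseteq[-n,n]\times[-3Rn,3Rn]$.

If $o\notin I_N$, then $X_N=0$. Otherwise $o$ lies on no wall, so $o\in W$. By planarity, an edge with both endpoints in $I_N$ cannot meet a wall. The component of $o$ in $I_N$ thus stays in $W$, and $X_N\le6Rn\le N/2$.
\end{proof}

\begin{remark}
The last paragraph is the only place in the proof of Theorem \ref{t.main} where planarity is used.
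\end{remark}

\section{The phase transition is sharp}\label{s.sharp}

We now improve the constant $1/16$ to a probability close to $1$, at a scale that we allow to depend on $N$.

\begin{proposition}\label{p.summable}
Assume \eqref{e.H}. There is $c>0$ such that for every sufficiently large $L_*$, there is $N_*$ with the following property. For every $N\ge N_*$, there is $L(N)\in[L_*,N/2]$ such that
\[
\P_{p_1}\big(X_N>L(N)\big)\le\exp\big(-c\sqrt{\log L(N)}\big).
\]
\end{proposition}

The proof rests on a differential inequality. Let $F$ be a set of representatives of the orbits of vertices.

\begin{lemma}\label{l.diff}
Let $N\ge1$ and $L>R^8$. For all $p\in[p_1,p_2]$ outside a set of Lebesgue measure at most $|F|L^{-1/4}$,
\[
\frac{d}{dp}\P_p(X_N>L)\ge\frac{c_0}8\,\log L\cdot\P_p(X_N>L)\cdot\P_p(\sqrt L<X_N\le L).
\]
\end{lemma}

\begin{proof}
Let $f_z=\1\{X_N(z)>L\}$ and $J(p)=\sum_{z\in F}\frac{d}{dp}\E_pf_z$. Since $J\ge0$ and $\int_0^1J\le|F|$, we have $J(p)\le L^{1/4}$ outside a set of measure at most $|F|L^{-1/4}$. Fix such a $p$, and define
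\[
g=-\1\{\sqrt L<X_N\le L\},\qquad
g_i=\1\big\{\sqrt L<X_N(\omega^{i\to0})\le L<X_N(\omega^{i\to1})\big\}.
\]
As $X_N$ is increasing, $\nabla_ig\le g_i\le\nabla_if_o$. As $f_og=0$,
\[
\Cov_p(f_o,g)=\P_p(X_N>L)\,\P_p(\sqrt L<X_N\le L).
\]

Suppose that $g_i=1$. The component of $o$ in $I_N(\omega^{i\to0})$ has at least $\sqrt L/R$ vertices. Each of them is in the same component as $o$ in both $\omega^{i\to0}$ and $\omega^{i\to1}$, and so satisfies $\nabla_if_z=1$. Taking expectations, we get
\[
\frac{\sqrt L}R\,\E_pg_i\le\sum_{z\in V}\E_p\nabla_if_z\le\sum_{z\in F}\sum_{i'}\E_p\nabla_{i'}f_z=J(p).
\]
The second inequality follows by translating each pair $(z,i)$ so that its vertex lies in $F$; distinct pairs have distinct images. Thus $\E_pg_i\le RL^{-1/4}\le L^{-1/8}$ for every bit $i$, and Lemma \ref{l.tal} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.summable}]
Let $L_*$ be large. By Proposition \ref{p.enclose} and \eqref{e.big}, we can choose $N_*\ge2L_*$ such that, for all $N\ge N_*$,
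\begin{equation}\label{e.ends}
\P_q(X_N\le N/2)\ge1/16\qquad\text{and}\qquad\P_{p_1}(X_N\le L_*)<1/32 .
\end{equation}
Fix such an $N$. Define $L_0=N/2$ and $L_{k+1}=\sqrt{L_k}$, and let $K\ge1$ be the first index with $L_K<L_*$. For $k<K$, put $\delta_k=(\log L_k)^{-1/4}$. This sequence is geometric with ratio $2^{1/4}$, so for large $L_*$,
\[
\sum_{k<K}\delta_k\le7(\log L_*)^{-1/4}\le\min(1/32,\ q-p_1).
\]
Set $q_0=q$ and $q_{k+1}=q_k-\delta_k$, so that $q_k\ge p_1$ for all $k\le K$. Let $u_k=\P_{q_k}(X_N\le L_k)$. By \eqref{e.ends} and monotonicity, $u_0\ge1/16$ and $u_K<1/32$. Hence there is $k<K$ with $u_k-u_{k+1}\ge\delta_k$.

For every $p\in[q_{k+1},q_k]$, monotonicity gives $\P_p(X_N\le L_k)\ge u_k$ and $\P_p(X_N\le L_{k+1})\le u_{k+1}$. Therefore
\[
\P_p\big(\sqrt{L_k}<X_N\le L_k\big)\ge\delta_k .
\]
We integrate Lemma \ref{l.diff} with $L=L_k$ over this interval. For large $L_*$, the exceptional set has measure at most $\delta_k/2$, and on it the derivative is still nonnegative. We obtain
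\[
\P_{p_1}(X_N>L_k)\le\P_{q_{k+1}}(X_N>L_k)\le\exp\Big(-\frac{c_0}{16}\,\delta_k^2\log L_k\Big)=\exp\Big(-\frac{c_0}{16}\sqrt{\log L_k}\Big).
\]
So we may take $L(N)=L_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Assume \eqref{e.H}. Choose $L_*$ large enough for Proposition \ref{p.summable}, and such that
\[
\sum_{i\ge0}\exp\big(-c\sqrt{\log(2^iL_*)}\big)\le\frac12 .
\]
Let $N_*$ be the corresponding constant and let $N\ge N_*$. Define $N_0=N$ and $N_{j+1}=L(N_j)$, up to the first index $r$ with $N_r<N_*$. Each step divides the scale by at least $2$, so $N_j\ge2^{r-j}L_*$ for $1\le j\le r$. By a union bound, with $\P_{p_1}$-probability at least $1/2$,
\[
X_{N_j}\le N_{j+1}\qquad\text{for all }0\le j<r .
\]
On this event, Lemma \ref{l.basic}(c) gives $X_{N_0}=X_{N_1}=\dots=X_{N_{r-1}}\le N_r<N_*$. Thus $\P_{p_1}(X_N\le N_*)\ge1/2$ for every $N\ge N_*$, which contradicts \eqref{e.big}.
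\end{proof}

\section{Consequences for bootstrap percolation}\label{s.bootstrap}

Let $\mathcal N=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$. This is the neighbourhood of the origin in the triangular lattice, and it contains that of the square lattice.

\begin{corollary}\label{c.bootstrap}
Let $\mathcal U$ be any family of subsets of $\mathcal N$, and let $p_*$ be the critical density of $\mathcal U$-bootstrap percolation. For every $p>p_*$, the infection time of the origin has an exponential tail.
\end{corollary}

\begin{proof}
Put one bit $\omega_z$ at each site. Let $\phi_z(\omega,A)=1$ if $\omega_z=1$ or if $z+U\subseteq A$ for some $U\in\mathcal U$. Up to a shift of time by one unit, this is $\mathcal U$-bootstrap percolation. Conditions (i) and (ii) hold on the triangular lattice. If some rule lies in an open half-plane $\{\ell>0\}$, then (iii) holds too, and Theorem \ref{t.main} applies.

Otherwise the convex hull of every rule $U$ contains $0$. There is then a closed walk of positive length with steps in $U$; let $C_U$ be its set of sites. Consider the finite Minkowski sum $S=\sum_{U\in\mathcal U}C_U$. For $z\in S$ and $U\in\mathcal U$, moving the $U$-th summand of $z$ one step along its walk shows that $z+U$ meets $S$. So if $S$ is initially healthy, it stays healthy. Hence $p_*=1$, and there is nothing to prove.
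\end{proof}

In the \emph{kinetically constrained model} associated with $\mathcal U$, the state of $z$ is resampled at rate one, and set to infected with probability $p$, provided that $z+U$ is entirely infected for some $U\in\mathcal U$. The measure $\P_p$ is reversible. Two facts are known for every two-dimensional family. First, $\P_p$ is ergodic if and only if bootstrap percolation almost surely infects the whole lattice \cite{CMRT}. Second, the spectral gap of the generator is positive for $p>\tilde p$, where $\tilde p$ is the infimum of the densities at which the bootstrap infection time has an exponential tail \cite{H21}. Corollary \ref{c.bootstrap} says that $\tilde p=p_*$, which gives the following.

\begin{corollary}\label{c.kcm}
Let $\mathcal U$ be any family of subsets of $\mathcal N$. The associated kinetically constrained model is not ergodic for $0<p<p_*$, and it has a positive spectral gap for $p_*<p<1$.
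\end{corollary}

\section{Necessary and sufficient condition for $v=0$}\label{s.game}

We turn to the game of \cite{SZ}. Let $\LL=\{(x,y)\in\Z^2:x+y\text{ is even}\}$, with edges from $(x,y)$ to $(x\pm1,y\pm1)$. Each edge is open with probability $p$, independently, and both players know the configuration. At each stage Player 1 chooses the sign of the vertical step. Knowing this choice, Player 2 chooses the sign of the horizontal step. The cost $c_m$ of stage $m$ is $1$ if the edge crossed is open, and $0$ otherwise. Player 1 minimizes $\limsup_n\frac1n\sum_{m\le n}c_m$, and Player 2 maximizes it. By \cite{SZ}, the game has a value $v_p$, which is deterministic and does not depend on the initial position.

\begin{definition}
A \emph{trap} is a nonempty set $S\subseteq\LL$ with the following property. For every $(x,y)\in S$, there is $\sigma\in\{-1,1\}$ such that both vertices $(x\pm1,y+\sigma)$ belong to $S$ and are joined to $(x,y)$ by closed edges.
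\end{definition}

By ergodicity, a trap exists with probability $0$ or $1$. Let $p_*$ be the infimum of the parameters for which this probability is $0$.

\begin{theorem}\label{t.game}
We have $0<p_*\le p_c$, and the following hold almost surely.
\begin{enumerate}
\item[(a)] If $p<p_*$, there is a trap. From any initial position, Player 1 can ensure that $\sum_mc_m<\infty$. In particular $v_p=0$.
\item[(b)] If $p>p_*$, there is no trap, and $v_p>0$.
\end{enumerate}
Thus, for every $p\ne p_*$, the value is $0$ if and only if there is a trap.
\end{theorem}

\begin{proof}
We first build an automaton. Take one bit per edge, equal to $1$ if the edge is open. Set $\phi_z(\omega,A)=1$ if, for each of the two vertical directions, one of the two edges leaving $z$ in that direction is open or ends in $A$. After a linear identification of $\LL$ with $\Z^2$, this is a planar automaton. Indeed, (iii) holds because $z$ is infected as soon as its two right neighbours are.

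By induction, $\tau_z\le t$ if and only if Player 2 can force the token, started at $z$, across an open edge within $t$ stages. No vertex of a trap is ever infected, and the set of vertices that are never infected is a trap unless it is empty. So $p_*$ is the critical parameter of this automaton.

\subsection*{Case 1: $p<p_*$}
The case $p=0$ is trivial, so let $p>0$ and let $S$ be a trap. Every vertex of $S$ is joined by closed edges to a left neighbour and to a right neighbour in $S$. Hence $S$ contains a closed path $\{(x,\gamma(x)):x\in\Z\}$.

Player 1 moves vertically towards this path. Until the path is reached, the vertical distance to it is even, and at each stage it either stays the same or decreases by $2$. If it never vanished, then from some stage on, $\gamma$ evaluated at the abscissa of the token would be strictly monotone in time. The token would never return to a column, and $\gamma$ would contain an infinite diagonal half-line of closed edges. Almost surely there is no such half-line. So the token reaches $S$, where Player 1 keeps it at no cost.

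\subsection*{Case 2: $p>p_*$}
We use a block strategy like the one in \cite[Section 6]{SZ}. Divide the plane into squares of side $n$, and call a square \emph{good} if $\tau_z\le n$ for all its vertices. This event depends only on the edges within distance $n$ of the square. By Theorem \ref{t.main}, a square is bad with probability $\delta\le Cn^2e^{-cn}$. Fix $n$ such that $\delta<102^{-2}$.

Player 2 plays in rounds of $8n$ stages. If a round begins in a good square, he forces the crossing of an open edge during its first $n$ stages. At all other stages he moves right. During a round, the column index of the current square increases by $6$, $7$ or $8$, and its row index changes by at most $8$. So there are at most $51^r$ possibilities for the squares in which the first $r$ rounds begin. Along each of these sequences, the squares are good independently. The probability that some sequence has at least $r/2$ bad squares is therefore at most $(102\sqrt\delta)^r$.

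By the Borel--Cantelli lemma, for all large $r$ and whatever Player 1 does, at least half of the first $r$ rounds contain an open edge. Hence $v_p\ge1/(16n)$.

\medskip
It remains to locate $p_*$. The vertices of a horizontal chain of closed squares form a trap, and such a chain exists for small $p$ by \cite[Section 7]{SZ}. Thus $p_*>0$. Since $v_p=1$ for $p\ge p_c$ by \cite[Section 5]{SZ}, Case 1 gives $p_*\le p_c$.
\end{proof}

\section{Perspectives}\label{s.persp}

We close with some questions that our method leaves open.

\begin{itemize}
\item Is the transition sharp for all two-dimensional families of finite range? Lemmas \ref{l.cross}, \ref{l.margin} and \ref{l.diff} do not use planarity. The missing ingredient is a way to stop an infection that can jump over a wall.
\item Is there a trap at $p=p_*$? More generally, which planar automata have a continuous phase transition? Our proof uses information at all scales and gives no finite-size criterion for survival.
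\item For $p<p_*$, does a trap exist within a horizontal half-plane? A positive answer would bring the characterization of $v_p=0$ closer to one in terms of paths.
\item Is the probability of never being infected bounded below by a power of $p_*-p$, as it is in oriented percolation?
\end{itemize}

\end{document}
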